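\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,cite}
\newcommand{\p}{\partial}
\newcommand{\ve}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hU}{\widehat{U}}
\newcommand{\tV}{\widetilde{V}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\theoremstyle{definition}
\newtheorem*{main}{Main Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\title{The focusing Ablowitz-Ladik lattice and universality\\ at the elliptic umbilic catastrophe}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
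We prove that the tritronqu\'ee solution of the Painlev\'e I equation describes the gradient catastrophe of the focusing Ablowitz-Ladik lattice, of a large class of non-integrable lattices, and of the focusing nonlinear Schr\"odinger equation with an arbitrary analytic nonlinearity. This establishes the elliptic case of Dubrovin's universality conjecture for catastrophes that occur where the modulational instability is strongest, with analytic Cauchy data posed at a fixed time close enough to the catastrophe. The proof does not use integrability.
\end{abstract}

\section{Introduction}

The focusing Ablowitz-Ladik (AL) equation \cite{AL} is the case $\mu=1$, $f=\mathrm{const}$ of the family of lattices
\begin{equation}\label{lat}
i\ve\,\dot q_n+\tfrac12\left(1+\mu|q_n|^2\right)(q_{n+1}+q_{n-1})+f(|q_n|^2)q_n=0,
\end{equation}
where $\mu\ge0$ and $f$ is real analytic. The case $\mu=0$ is the discrete nonlinear Schr\"odinger equation, and the continuous counterpart of \eqref{lat} is
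\begin{equation}\label{nls}
i\ve\,\psi_t+\tfrac12\ve^2\psi_{xx}+f(|\psi|^2)\psi=0 .
\end{equation}

Liu, Wang and Zhang \cite{LWZ} identified an extension of the AL hierarchy with the topological deformation, in the sense of \cite{DZ}, of a dispersionless hierarchy. Their theorem is an identity of formal power series in $\ve$. It does not say whether true solutions follow the dispersionless limit, or what they do when this limit breaks down. In the focusing case both questions are delicate, because the limit is elliptic and perturbations are amplified by a factor $e^{c/\ve}$ in a time of order one.

Dubrovin, Grava and Klein \cite{DGK} proposed an answer for the cubic equation \eqref{nls}. Dubrovin \cite{Du08} extended it to Hamiltonian perturbations of two-component elliptic systems, integrable or not; see also \cite{DGKM}. According to this \emph{universality conjecture}, the perturbed solution near a generic gradient catastrophe is given by the tritronqu\'ee solution of the Painlev\'e I equation. Bertola and Tovbis \cite{BT} proved it for classes of solutions of the cubic equation \eqref{nls}, and Lu and Miller \cite{LM} obtained the analogous result for the sine-Gordon equation. Both proofs rely on a Riemann-Hilbert problem. For a general focusing nonlinearity, the dispersionless limit has been justified for analytic data and short times \cite{Ge,Th}. We know of no earlier proof of the conjecture for the AL lattice, or for any non-integrable equation with an elliptic limit.

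We consider systems of two conservation laws
\begin{equation}\label{sys}
U_t=\p_x\cG_\ve(U),\qquad \cG_\ve(U)=\cD U+\cM F(\cT U),
\end{equation}
of one of the following two types, where $\Lambda=e^{\ve\p_x}$.
\begin{enumerate}
\item[(L)] \emph{Lattices.} Here $\cD=0$, $\cM=\int_{-1/2}^{1/2}\Lambda^a\,\mathrm{d}a$, and $\cT U=(\Lambda^aU)_{a\in\mathcal I}$ for a finite set $\mathcal I\subset\mathbb R$. The function $F$ is any real analytic function such that $\cG_\ve=\cG_{-\ve}$. Note that $\p_x\cM=\ve^{-1}(\Lambda^{1/2}-\Lambda^{-1/2})$.
\item[(S)] \emph{The equation \eqref{nls}.} Here $\rho=|\psi|^2$, $v=\ve\,\p_x\arg\psi$, $U=(\rho,\rho v)$, $\cM=1$, and
\[
\cD U=\Big(-\rho v,\ \frac{\ve^2}4\rho_{xx}\Big),\quad \cT U=(\rho,\rho v,\ve\rho_x),\quad
F=\Big(0,\ \int^\rho\!\rho f'\,\mathrm{d}\rho-\rho v^2-\frac{\ve^2\rho_x^2}{4\rho}\Big).
\]
\end{enumerate}
The lattice \eqref{lat} is of type (L). Indeed, put $\rho(n\ve)=|q_n|^2$, $v(n\ve+\ve/2)=\arg(q_{n+1}/q_n)$, $m=1+\mu\rho$ and $U=(\int \mathrm{d}\rho/m,\,v)$. Then
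\[
F=\Big(-\sqrt{\rho(x+\tfrac\ve2)\rho(x-\tfrac\ve2)}\,\sin v,\ \ f(\rho)+\frac{m}{2\sqrt\rho}\sum_\pm\sqrt{\rho(x\pm\ve)}\,\cos v(x\pm\tfrac\ve2)\Big).
\]

The linearization of $\cG_\ve$ at a constant state $U$ acts on $e^{i\theta x/\ve}$ by a matrix
\[
B(U,\theta)=G'(U)-\theta^2H(U)+O(\theta^4),\qquad G=\cG_0,
\]
which is even in $\theta$ and real for real $U$. Let $\nu(U,\theta)$ be the largest imaginary part of its eigenvalues. For real $U$ the wave $e^{i\theta x/\ve}$ grows at the rate $|\theta|\nu(U,\theta)/\ve$.

Let $V$ be a real solution of the dispersionless system $V_t=G(V)_x$. We assume that it is $2\pi$-periodic in $x$, continuous for $t\le0$ close to $0$, and takes values at which $F$ is analytic. Our first hypothesis says that $V$ has a generic elliptic umbilic catastrophe at the origin.
\begin{enumerate}
\item[(A1)] $V$ extends analytically across the line $t=0$ outside $2\pi\mathbb Z$. At $V_c=V(0,0)$ the matrix $G'$ has an eigenvalue $\lambda_c$ with $\nu_c=\im\lambda_c>0$. Near the origin, $V$ is a right inverse of a real analytic map $U\mapsto(x,t)$ whose first differential vanishes at $V_c$ and whose second differential does not.
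\end{enumerate}
As we recall in Sect.\,2, there is then an eigenvector $e$ of $G'(V_c)$ with eigenvalue $\lambda_c$ such that
\begin{equation}\label{sqrt}
V=V_c+2\re\big(e\sqrt\zeta\big)+O(|\zeta|),\qquad \zeta=i(x+\lambda_ct).
\end{equation}
All fractional powers are principal. Let $\lambda(U,\theta)$ be the eigenvalue of $B(U,\theta)$ close to $\lambda_c$, and define $\al,\beta,\gamma$ by
\[
\al=i\,\nabla\lambda(V_c,0)\cdot e,\qquad \beta=i\,\nabla\lambda(V_c,0)\cdot\bar e,\qquad \lambda(V_c,\theta)=\lambda_c-i\gamma\theta^2+O(\theta^4).
\]
The other two hypotheses say that the instability is strongest at the catastrophe.
\begin{enumerate}
\item[(A2)] $\re\gamma>0$, and $\nu(V(x,0),\theta)<\nu_c$ for real $x,\theta$ unless $x\in2\pi\mathbb Z$ and $\theta=0$.
\item[(A3)] There is $c>0$ such that $\re\big[\al\sqrt{iy}+\beta(\sqrt{s-iy}-\sqrt s)\big]\ge c|y|^{1/2}$ for all $y\in\mathbb R$, $s\ge0$.
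\end{enumerate}
For the cubic and quintic equations \eqref{nls}, these two hypotheses just say that $\rho(\cdot,0)$ attains its maximum only at the catastrophe, and has a square root cusp there (Corollary \ref{power}).

The tritronqu\'ee solution $\Omega$ of $\Omega''=6\Omega^2-Z$ is the meromorphic solution with
\[
\Omega(Z)=-\sqrt{Z/6}+O(Z^{-2})
\]
as $Z\to\infty$ in closed subsectors of $|\arg Z|<4\pi/5$; see \cite{JK}. Costin, Huang and Tanveer \cite{CHT} proved that it has no poles in this sector or at $Z=0$. Letting $s\to\infty$ in (A3) gives $|\arg\al|<\pi/4$. Hence
\[
b=\Big(\frac{\al}{2\sqrt6\,\gamma}\Big)^{2/5}\quad\text{satisfies}\quad |\arg b|<\frac25\Big(\frac\pi4+\frac\pi2\Big)=\frac{3\pi}{10}.
\]
Therefore the function $Y(X)=-\sqrt{6/b}\;\Omega(bX)$ satisfies
\begin{equation}\label{PI}
2\gamma Y''+\al(Y^2-X)=0,\qquad Y=\sqrt X+O(X^{-2}),
\end{equation}
where the asymptotics holds in a sector of half-opening larger than $\pi/2$. Let $\re X>-\ell_*$ be the largest half-plane of this form on which $Y$ has no poles. Then $\ell_*>0$.

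\begin{main}
Let \eqref{sys} be of type (L) or (S), and let $V$ satisfy (A1)--(A3). There is $\tau_0>0$ such that the following holds for every $t_0\in(-\tau_0,0)$. Let $U^\ve$ be the solution of \eqref{sys} with real periodic data
\[
U^\ve(\cdot,t_0)=V(\cdot,t_0)+O(\ve^2),
\]
locally uniformly in the maximal strip of holomorphy of $V(\cdot,t_0)$. Fix $0\le\ell<\ell_*$ and $M>0$. Then for small $\ve$ the solution exists for $t_0\le t\le\ell\ve^{4/5}/\nu_c$, it satisfies $U^\ve=V+O(\ve^{2/5})$ uniformly for $t_0\le t\le0$, and
\begin{equation}\label{mainf}
U^\ve(x,t)=V_c+2\ve^{2/5}\re\Big[e\,Y\big(\ve^{-4/5}\zeta\big)\Big]+O\big(\ve^{3/5}|\log\ve|^{1/2}\big)
\end{equation}
uniformly on the part of this time interval where $|\zeta|\le M\ve^{4/5}$.
\end{main}

This is the asymptotics predicted in \cite{DGK,Du08}. It holds through the catastrophe and up to any rescaled time before the first pole of $Y$. The conjecture is more general than our theorem in three respects: it does not assume (A2) and (A3), it allows data at earlier times, and it predicts the error $O(\ve^{4/5})$.

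The use of shrinking strips of analyticity is classical \cite{Ni}, and G\'erard \cite{Ge} applied it to \eqref{nls}. It is also known that singularities of elliptic systems arrive from the complex domain \cite{CEHL}. Our strip follows the complex branch point of $V$ at a distance of order $t^2+\ve^{4/5}$. The key observation is that, for a conservation law, the $L^2$ norm over the \emph{area} of the strip changes essentially through boundary terms only. The gradient of $V$, which is not integrable in time, then drops out of the basic estimate.

The branch point is studied in Sect.\,2, and an approximate solution is constructed in Sect.\,3. Sect.\,4 contains the energy estimate. In Sect.\,5 we prove the Main Theorem and verify its hypotheses for \eqref{lat} and \eqref{nls}. Sect.\,6 collects concluding remarks.

\section{The dispersionless solution in the complex domain}

In this section $\tau=-t$. Let $\lambda_\pm(U)$ be the eigenvalues of $G'(U)$ close to $\lambda_c$ and $\bar\lambda_c$. Let $r_\pm$ be holomorphic Riemann invariants that vanish at $V_c$ and are conjugate for real $U$. The map in (A1) satisfies the hodograph equations
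\begin{equation}\label{hod}
\frac{\p x}{\p r_\mp}+\lambda_\pm\frac{\p t}{\p r_\mp}=0 .
\end{equation}
Put $\zeta_+=\zeta$ and $\zeta_-=-i(x+\bar\lambda_ct)$. Since $\mathrm{d}t=0$ at $V_c$, \eqref{hod} gives $\p\zeta_\pm/\p r_\mp=O(|r|^2)$. After rescaling $r_\pm$ we therefore have
\begin{equation}\label{umb}
\zeta_\pm=r_\pm^2+O(|r|^3),\qquad \zeta_++\zeta_-=2\nu_c\tau .
\end{equation}
We choose the sign so that $r_+\sim\sqrt\zeta$ on $V$. This gives \eqref{sqrt} with $e=\p U/\p r_+$.

\begin{lem}\label{struct}
There are functions $z,V_*,e_*$ of $t$, holomorphic in $\sqrt\tau$ near $\tau=0$, such that
\[
z=\lambda_c\tau+O(\tau^{3/2}),\quad V_*=V_c+O(\sqrt\tau),\quad e_*=e+O(\sqrt\tau),\quad G'(V_*)e_*=\lambda_*e_*,\quad \dot z=-\lambda_*,
\]
where $\lambda_*=\lambda_+(V_*)$. For small $\tau>0$, $V$ is holomorphic in the strip $|\im x|<\im z$ and has a branch point at $z$. Put
\[
\omega=i(x-z),\qquad s=2\im z,\qquad d=\operatorname{dist}(x,z+2\pi\mathbb Z),\qquad \Theta=\sqrt\tau+\sqrt{d/\tau}.
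\]
For some $\eta_0>0$ the following estimates hold in the upper half of the strip, with $j+n\ge1$.
\begin{enumerate}[(a)]
\item $|V-V_*|\le Cd^{1/2}$ and $|\p_x^j\p_t^nV|\le C_{jn}d^{1/2-j-n}$.
\item If $|\omega|$ is small, then $V-V_*=e\sqrt\omega+\bar e(\sqrt{s-\omega}-\sqrt s)+O\big((\tau+d)^{1/2}d^{1/2}\big)$.
\item If $|\omega|\le\eta_0\tau$, then $V-V_*=e\sqrt\omega+O(\Theta d^{1/2})$ and
\[\p_x^j\p_t^nV=e\,i^{j+n}\lambda_c^n\,\p_\omega^{j+n}\sqrt\omega+O(\Theta d^{1/2-j-n}).\]
\item If $|\omega|\ge\eta_0\tau$ is small, then $\p_t^n\big(V-V_c-e\sqrt{\zeta_+}-\bar e\sqrt{\zeta_-}\big)=O(d^{1-n})$ for all $n\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\sigma=\sqrt\tau$ and $r_\pm=\sigma\hat r_\pm$. By \eqref{umb}, the equation $t=-\sigma^2$ reads $\hat r_+^2+\hat r_-^2=2\nu_c+O(\sigma)$. It defines $\hat r_-$ as a holomorphic function of $(\hat r_+,\sigma)$ near $(0,0)$, with value $\sqrt{2\nu_c}$ there. On this curve $\zeta_+/\sigma^2=\hat r_+^2+O(\sigma)$ has a unique critical point in $\hat r_+$, which is nondegenerate. Let $z$ and $V_*$ be the values of $x$ and $U$ at this point. By the Morse lemma with a parameter, we obtain for $|\omega|\le4\eta_0\tau$ a branch
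\begin{equation}\label{fold}
U=V_c+\sigma\Phi(\varpi,\sigma),\qquad \varpi=\sqrt{\omega/\tau},\qquad \Phi(\varpi,0)=e\varpi+\bar e\sqrt{2\nu_c-\varpi^2},
\end{equation}
of the inverse map, with $\Phi$ holomorphic near the origin. We set $e_*=\p_\varpi\Phi(0,\sigma)$.

Suppose next that $x$ lies in the upper half of the strip and that $|\omega|\ge\eta_0\tau$ is small. Then $|\zeta_+|\asymp|\zeta_-|\asymp d$ and $|\arg\zeta_\pm|<3\pi/4$ on a complex polydisc of radius $cd$ around $(x,t)$. Rescale $r_\pm$ by $\sqrt d$ in \eqref{umb}. The implicit function theorem gives a unique holomorphic branch $r_\pm=\sqrt{\zeta_\pm}+O(d)$. By uniqueness it agrees with $V$ for real $x$, and with \eqref{fold} on the overlap. Away from the origin $V$ is holomorphic by (A1), and in the lower half of the strip we use reflection.

Cauchy's estimates now give (d), and also (a) and (c) for $n=0$. The time derivatives in (a) and (c) are obtained from $V_t=G'(V)V_x$. For $|\omega|\le\eta_0\tau$, (b) follows from
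\[
\Phi(\varpi,\sigma)-\Phi(0,\sigma)=\Phi(\varpi,0)-\Phi(0,0)+O(\sigma\varpi)
\]
and $s=2\nu_c\tau+O(\tau^{3/2})$. For $|\omega|\ge\eta_0\tau$ it follows from (d), because $\zeta_+=\omega+O(\tau^{3/2})$, $\zeta_-=s-\omega+O(\tau^{3/2})$ and $V_*=V_c+\bar e\sqrt s+O(\tau)$. Finally, the coefficient of $\omega^{-1/2}$ in $V_t=G'(V)V_x$ gives $G'(V_*)e_*=-\dot z\,e_*$. The lemma is proved.
\end{proof}

The next lemma says that the branch point approaches the real axis faster than the neighbouring characteristics.

\begin{lem}\label{speed}
If $\omega=\Delta+iy$ with $0<\Delta\le s/2$, and if $|\omega|$ and $\tau$ are small, then
\[
\im\big[\nabla\lambda_+(V_*)\cdot(V-V_*)\big]\le-c\,d^{1/2}+C\Delta\tau^{-1/2}.
\]
\end{lem}

\begin{proof}
By Lemma \ref{struct}(b), the left hand side equals $-\re[\al\sqrt\omega+\beta(\sqrt{s-\omega}-\sqrt s)]+o(d^{1/2})$. Since $|\arg\al|<\pi/4$, we have $\re(\al\omega^{-1/2})\ge c|\omega|^{-1/2}$ in the right half-plane. Hence
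\[
\re\big(\al\sqrt\omega\big)\ge\re\big(\al\sqrt{iy}\big)+c\Delta d^{-1/2}.
\]
Moreover $|\sqrt{s-\omega}-\sqrt{s-iy}|\le C\Delta\tau^{-1/2}$. It remains to use (A3) and $|y|^{1/2}+\Delta d^{-1/2}\ge d^{1/2}$. The lemma is proved.
\end{proof}

\section{An approximate solution}

Fix $\ell_1$ with $\ell<\ell_1<\ell_*$, and put
\[
h=\ve^{2/5},\qquad K=(1+\ell_1)/\nu_c,\qquad T=Kh^2,\qquad k=i\lambda_cK .
\]
From now on $V,z,V_*,e_*,\omega,d,\Theta$ are evaluated at the \emph{retarded} time $t-T$ unless an argument is shown, and $\tau=T-t$. We consider $t_0\le t\le\ell h^2/\nu_c$ and work in the half-strip $\Sigma_t=\{0\le\im x\le\delta\}$, where
\[
\delta=\im z-\Delta,\qquad \Delta=\kappa^2\tau^2+h^2 .
\]
The small constant $\kappa$ is fixed in Sect.\,4. Since $\nu_c\tau\ge(1+\ell_1-\ell)h^2$, we have
\begin{equation}\label{strip}
\delta\asymp\tau,\qquad \dot\delta=-\im\lambda_*+2\kappa^2\tau<0,\qquad h^2\le\Delta\le C\tau,\qquad d\ge\Delta\ \text{ in }\Sigma_t .
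\end{equation}
Constants may depend on $\ell,\ell_1,\kappa$ and $t_0$, but not on $t$ or $\ve$. Note that real shifts of size $O(\ve)$ change $d$ only by a factor $1+o(1)$.

We regularize the dispersionless solution by replacing it with its Taylor polynomial at the retarded time,
\[
\tV=V+V_1+V_2,\qquad V_1=TV_t,\qquad V_2=\tfrac12T^2V_{tt}.
\]
The same operation applied to the square root gives
\begin{equation}\label{pp}
p=p_0+p_1+p_2,\qquad p_j(X)=\frac{k^j}{j!}\p_X^j\sqrt X,\qquad p^2=X+k+2p_1p_2+p_2^2 .
\end{equation}
Since $\re k=-1-\ell_1$, the function $\varphi(X)=Y(X+k)-p(X)$ is holomorphic near $\re X\ge1$. By \eqref{PI} it satisfies $\varphi^{(j)}=O(|X|^{-2-j})$ there. We define
\[
W_+=h\,e_*\sum_{n\in\mathbb Z}\varphi\Big(\frac{\omega+2\pi in}{h^2}\Big),\qquad W_-(x)=\overline{W_+(\bar x)},\qquad \hU=\tV+W_++W_- .
\]
Let $d_+=d$, and let $d_-$ be the distance from $x$ to $\bar z+2\pi\mathbb Z$. In $\Sigma_t$ we have $d_-\ge\max(d,c\tau)$ and
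\begin{equation}\label{bds}
|\p_x^jW_\pm|\le Ch^5d_\pm^{-2-j},\qquad |\hU-V|\le Ch^2d^{-1/2},\qquad |\p_x^{j}\hU|\le Cd^{1/2-j}\quad(j\ge1\text{ in the last bound}).
\end{equation}

Let $l_\pm$ be left eigenvectors of $G'(V_*)$ for $\lambda_\pm(V_*)$. We take them holomorphic in $V_*$ and conjugate for real $V_*$, with $l_+e=1$ at $V_c$.

\begin{pro}\label{resid}
The difference $w=U^\ve-\hU$ satisfies
\begin{equation}\label{weq}
w_t=\p_x\big(\cG_\ve(\hU+w)-\cG_\ve(\hU)+R\big)+J,
\end{equation}
where $R$ and $J$ are periodic, holomorphic, real on the real axis, and obey in $\Sigma_t$ the bounds
\[
|\p_x^jR|\le C_jh^5d^{-3/2-j},\qquad |\p_x^jJ|\le C_jh^5\tau^{-1/2}d^{-2-j},\qquad |l_+R|\le C\Theta h^5d^{-3/2}.
\]
\end{pro}

\begin{proof}
We have $\p_tW_+=\p_x\big(G'(V_*)W_+\big)+h\dot e_*\sum\varphi$. Let $-J$ be the sum of the last term and its reflection. The bound for $J$ follows from $\dot e_*=O(\tau^{-1/2})$. Then \eqref{weq} holds with $R=R_1+R_2+R_3$, where
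\begin{align*}
R_1&=G(\tV)-G(V)-G'(V)(V_1+V_2)-\tfrac12G''(V)(V_1,V_1),\\
R_2&=G(\hU)-G(\tV)-G'(V_*)W_+-G'(\bar V_*)W_-,\\
R_3&=\cG_\ve(\hU)-G(\hU).
\end{align*}
Write $W=W_++W_-$ and $\widetilde A=\int_0^1G'(\tV+\sigma W)\,\mathrm{d}\sigma$. Taylor's formula, Lemma \ref{struct}(a) and \eqref{bds} give
\begin{align*}
R_1&=G''(V)(V_1,V_2)+\tfrac12G''(V)(V_2,V_2)+O(h^6d^{-3/2}),\\
R_2&=\big(\widetilde A-G'(V_*)\big)W_++\big(\widetilde A-G'(\bar V_*)\big)W_-,\\
R_3&=\ve^2H(\hU)\hU_{xx}+O(\ve^2d^{-1}+\ve^3d^{-5/2}).
\end{align*}
There is no term of order $\ve$ in $R_3$ because $\cG_\ve$ is even in $\ve$. The two brackets in $R_2$ are $O(d_+^{1/2})$ and $O(d_-^{1/2})$. As $\ve^2=h^5$ and $d\ge h^2$, each $R_i$ is $O(h^5d^{-3/2})$. Every $x$-derivative of these expressions costs at most a factor $d^{-1}$. This proves the first bound.

The third bound follows from the first if $d\ge\eta_0\tau$, so let $d=|\omega|\le\eta_0\tau$. Put $X=\omega/h^2$, and write $\simeq$ for equality up to $O(\Theta h^5d^{-3/2})$. We have $\Theta\ge2d^{1/4}\ge2h^{1/2}$, so the remainders displayed above are $\simeq0$. The same holds for the contributions of $W_-$ and of the terms with $n\neq0$ in $W_+$. By Lemma \ref{struct}(c), $V-V_*$, $V_1$ and $V_2$ are equal to $he\,p_0$, $he\,p_1$ and $he\,p_2$ with relative errors $O(\Theta)$. Evaluating $G''$ and $H$ at $V_c$, we obtain
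\[
R_1\simeq\frac{h^2}2G''(e,e)(2p_1p_2+p_2^2),\quad R_2\simeq\frac{h^2}2G''(e,e)(2p\varphi+\varphi^2),\quad R_3\simeq-h^2He\,Y''(X+k).
\]
At $V_c$, first order perturbation theory gives $l_+G''(e,e)=-i\al$ and $l_+He=i\gamma$. Using \eqref{pp} we find
\[
l_+R\simeq-\frac{ih^2}{2}\Big[\al\big(Y(X+k)^2-X-k\big)+2\gamma Y''(X+k)\Big],
\]
which vanishes by \eqref{PI}. The proposition is proved.
\end{proof}

\section{The energy estimate in a shrinking strip}

Let $\la\cdot,\cdot\ra_y$ and $|\cdot|_y$ be the $L^2$ product and norm over one period of the line $\im x=y$. The product is linear in its first argument. We put
\[
\|w\|_y=|\cT w|_y,\qquad \|w\|^2=\int_0^\delta\|w\|_y^2\,\mathrm{d}y,\qquad \|w\|_\infty=\sup_{\Sigma_t}|\cT w| .
\]
In case (L) the norms $\|\cdot\|_y$ and $|\cdot|_y$ are equivalent.

Suppose that $w$ is periodic, holomorphic and real on the real axis. Let $n_\xi$ be the contribution of the Fourier modes $\pm\xi$ to $\|w\|^2$, for $\xi=0,1,2,\dots$. Parseval's identity gives
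\begin{equation}\label{four}
\|w\|_\delta^2\asymp\sum_\xi(\xi+\delta^{-1})n_\xi,\qquad \|w\|_0^2\le\delta^{-1}\|w\|^2 .
\end{equation}
Splitting the Fourier series at $\xi_0\ge\delta^{-1}$ and using the Cauchy-Schwarz inequality, we also get
\begin{equation}\label{agmon}
\|w\|_\infty\le C\big(\xi_0\|w\|+\xi_0^{-1}\|w_{xx}\|\big).
\end{equation}

We identify $\theta$ with the operator $-i\ve\p_x$, put $\vartheta=\min(|\theta|,1)$, and denote by $\cT_0$ the symbol of $\cT$ at $\theta=0$. We study operators
\begin{equation}\label{Bop}
\cB=\cD+\cM A\cT,\qquad A=F'(\cT_0V)+A_1,
\end{equation}
where $A_1$ is a bounded matrix function of $x$, whose first row vanishes in case (S). Thus $\cM A\cT$ is bounded for $\|\cdot\|_y$ in both cases. On the upper line we use the quadratic form
\[
Q(w)=|d^{1/4}w|_\delta^2+|l_-w|_\delta^2+\|\vartheta w\|_\delta^2,\qquad\text{which satisfies}\qquad \sqrt\Delta\,\|w\|_\delta^2\le CQ(w).
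\]

\begin{lem}\label{symm}
If $\tau_0$ and $\ve$ are small, there is a symmetric operator $S=S(t)$, acting along horizontal lines and independent of $y$, with the following properties.
\begin{enumerate}[(i)]
\item $\la Sw,w\ra_y\asymp\|w\|_y^2$ and $|\la\dot Sw,w\ra_y|\le C\tau^{-1/2}\|w\|_y^2$.
\item There is an operator $S_c$ that preserves real functions such that, for $g=\cB w+N$,
\[
|\la[\p_x,S]g,w\ra_y|+\tau^{-1/2}|\la(S-S_c)g,w\ra_y|\le C(\|w\|_y+\|N\|_y)\|w\|_y .
\]
\item $\im\la S\cB w,w\ra_\delta-\im\lambda_*\,\la Sw,w\ra_\delta\le-cQ(w)+C\big(\sup|A_1|+\ve+\Delta\tau^{-1/2}\big)\|w\|_\delta^2$.
\item $|\la SN,w\ra_\delta|\le C\big(|d^{-1/4}l_+N|_\delta+\|N\|_\delta\big)Q(w)^{1/2}$.
\end{enumerate}
The threshold $\tau_0$ and the constants in (i) and (iii) do not depend on $\kappa\le1$ or on $\ell$.
\end{lem}

\begin{proof}
For a matrix $Z$ we write $\im Z=(Z-Z^*)/2i$. Let $S_\infty=1$ in case (L), and $S_\infty=\operatorname{diag}(1+\theta^2/4,1)$ in case (S).

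\emph{Away from the catastrophe.} Let $U$ be real with $\nu(U,\theta)<\nu_c$. In a suitable real basis $B(U,\theta)$ is normal, or is a Jordan block with a small off-diagonal entry. Hence there is a real symmetric matrix $\widehat S>0$ with $\nu_c\widehat S-\im(\widehat SB)>0$. For large $|\theta|$ we may take $\widehat S=S_\infty$, with margin $\frac12\nu_cS_\infty$. In case (L) this is because $B\to0$. In case (S) it is because $\im(S_\infty B)$ is off-diagonal and bounded.

The condition on $\widehat S$ is convex, so we can use a partition of unity in $\theta$. By (A2), for each real $x_j\notin2\pi\mathbb Z$ we obtain a smooth, even, real symbol $S_j(\theta)>0$, equal to $S_\infty$ for large $|\theta|$, such that
\begin{equation}\label{lyap}
\nu_cS_j-\im\big(S_jB(V(x_j,0),\theta)\big)\ge c_jS_\infty .
\end{equation}
Freezing the coefficients shows that, for small $\tau$, (iii) holds for $S_j$ on functions supported in a small neighbourhood of $x_j$.

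\emph{Near the catastrophe.} Let $L$ be the matrix with rows $l_\pm$. Put $S^0=L^*L$ and $w_\pm=l_\pm w$. In the coordinates $w_\pm$ we have $B(V_*,\theta)=\operatorname{diag}(\lambda_+,\lambda_-)+O(\theta^2)$, and the first diagonal entry is $\lambda_*-i(\gamma+o(1))\theta^2$ as $\tau,\theta\to0$. Since $\re\gamma>0$ and $\im(\lambda_+-\lambda_-)>\nu_c$, the Hermitian form $\im\lambda_*\,S^0-\im(S^0B)$ is at least $c(\theta^2|w_+|^2+|w_-|^2)$ for small $\theta$ and $\tau$.

For $\theta$ bounded away from $0$, the construction \eqref{lyap} applies at $V_c$, and the inequality persists at $V_*$. We glue the two symbols by an even cutoff in $\theta$. This gives a symbol $S_0(t,\theta)$, equal to $S^0$ for small $\theta$, such that
\begin{equation}\label{frozen}
\im\la S_0B(V_*,\theta)w,w\ra_\delta-\im\lambda_*\la S_0w,w\ra_\delta\le-c\big(|w_-|_\delta^2+\|\vartheta w\|_\delta^2\big).
\end{equation}

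We have $\cB=B(V_*,\theta)+\cM(A_0+A_1)\cT$, where $A_0=F'(\cT_0V)-F'(\cT_0V_*)=O(d^{1/2})$. Let $w$ be supported where $d\le d_0$. Write $\cT w=\cT_0w+w'$ and $\cM S_0w=S^0w+w''$. Then $w'$ is supported within $O(\ve)$ of the support of $w$. Both $w'$ and $w''$ are bounded in $L^2$ by $C\|\vartheta w\|_\delta$; in case (S) this is claimed, and needed, only for the second component of $w''$. Hence
\[
\la S_0\cM A_0\cT w,w\ra_\delta=\la A_0\cT_0w,S^0w\ra_\delta+O\big(d_0^{1/4}\big)Q(w).
\]
Now $A_0\cT_0=G'(V)-G'(V_*)$. In the coordinates $w_\pm$, the first diagonal entry of this matrix is $\nabla\lambda_+(V_*)\cdot(V-V_*)+O(d)$, and its other entries are $O(d^{1/2})$. Lemma \ref{speed} therefore gives
\[
\im\la A_0\cT_0w,S^0w\ra_\delta\le-c|d^{1/4}w_+|_\delta^2+C\Delta\tau^{-1/2}\|w\|_\delta^2+O\big(d_0^{1/4}\big)Q(w).
\]
We add \eqref{frozen} and fix a small $d_0$. Then (iii) holds for $S_0$ on functions supported where $d\le d_0$.

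\emph{Gluing.} Choose finitely many smooth real functions $\chi_j$ of $\re x$ with $\sum\chi_j^2=1$, subordinate to the above neighbourhoods, with $\chi_0=1$ near $0$. Put $S=\sum\chi_jS_j\chi_j$. The commutators of $\chi_j$ with $\cB$ and with $\vartheta$ are $O(\ve)$ for the norm $\|\cdot\|_\delta$. In particular $Q(w)\le C\sum Q(\chi_jw)+C\ve^2\|w\|_\delta^2$, and (iii) follows by summation.

Property (i) holds because $\dot V_*=O(\tau^{-1/2})$. Let $S_c$ be obtained by replacing $V_*$ with $V_c$. It is real since then $l_-=\bar l_+$, and $S-S_c=O(\sqrt\tau)$. This gives (ii) in case (L). In case (S) we must also deal with the unbounded operator $\cD$, and we use the identity
\[
S=S_\infty+\frac{\ve^2}4\sum(\chi_j')^2\operatorname{diag}(1,0)+\sum\chi_j(S_j-S_\infty)\chi_j .
\]
Here $S_\infty$ commutes with $\p_x$, the first component of $\cD w$ contains no derivative, and the symbols $S_j-S_\infty$ have compact support. So $[\p_x,S]\cD$ and $\tau^{-1/2}(S-S_c)\cD$ are bounded on $L^2$, and (ii) follows.

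To prove (iv), note that $\|\chi_jw\|_\delta^2\le CQ(w)$ for $j\ne0$, and that $S_0-S^0$ vanishes for small $\theta$. Thus, up to $O(\|N\|_\delta Q(w)^{1/2})$, the pairing equals $\sum_\pm\la\chi_0^2\,l_\pm N,w_\pm\ra_\delta$. The Cauchy-Schwarz inequality gives (iv). The lemma is proved.
\end{proof}

We define the energy by $E(w)=\int_0^\delta\la Sw,w\ra_y\,\mathrm{d}y$, so that $E(w)\asymp\|w\|^2$.

\begin{pro}\label{energy}
Fix a sufficiently small $\kappa$. There are $\eta>0$ and, for each $C_0$, a function $\Gamma(t)\ge0$ with $\int\Gamma\,\mathrm{d}t\le C$ and $\Gamma\le C\Delta^{-1/2}$, for which the following holds. Let
\[
w_t=\p_x(\cB w+N)+J,\qquad |A_1|\le\eta\sqrt\Delta+C_0h^2\Delta^{-1/2},
\]
where $w,N,J,A$ are periodic, holomorphic in $\Sigma_t$, smooth up to the boundary, and real on the real axis. Then
\begin{equation}\label{en}
\frac{\mathrm{d}}{\mathrm{d}t}E(w)+cQ(w)\le\Gamma\|w\|^2+C\big(\tau^{-1/2}\|N\|+\|J\|\big)\|w\|+|\la SN,w\ra_\delta| .
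\end{equation}
\end{pro}

\begin{proof}
Put $g=\cB w+N$. Since $\p_y=i\p_x$ on holomorphic functions, an integration by parts gives
\[
\p_y\la Sg,w\ra_y=2i\la Sg_x,w\ra_y+i\la[\p_x,S]g,w\ra_y .
\]
We take imaginary parts and integrate in $y$ to obtain
\begin{align*}
\frac{\mathrm{d}}{\mathrm{d}t}E(w)={}&\dot\delta\la Sw,w\ra_\delta+\im\la Sg,w\ra_\delta-\im\la Sg,w\ra_0\\
&+\int_0^\delta\Big(\la\dot Sw,w\ra_y+2\re\la SJ,w\ra_y-\re\la[\p_x,S]g,w\ra_y\Big)\mathrm{d}y .
\end{align*}
No derivative of $A$ occurs in this identity. We have $\im\la S_cg,w\ra_0=0$. By Lemma \ref{symm}(i),(ii) and \eqref{four}, the term at $y=0$ and the integral are therefore bounded by
\[
C\tau^{-1/2}(\|w\|+\|N\|)\|w\|+C\|J\|\,\|w\|.
\]

By \eqref{strip}, we have $2\kappa^2\tau+\ve+\Delta\tau^{-1/2}\le3\kappa\sqrt\Delta+Ch^2\Delta^{-1/2}$. So Lemma \ref{symm}(iii) bounds the terms at $y=\delta$ by
\[
-cQ(w)+\big(C_1(\kappa+\eta)\sqrt\Delta+C_2h^2\Delta^{-1/2}\big)\|w\|_\delta^2+|\la SN,w\ra_\delta|,
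\]
where $c$ and $C_1$ do not depend on $\kappa$ or $\ell$. For small $\kappa$ and $\eta$, the term with $C_1$ is absorbed by $Q$. So is the term with $C_2$ when $\Delta\ge M_1h^2$ with $M_1$ large.

When $\Delta\le M_1h^2$ we use the dispersion. For $\xi\ge M_2h^{-2}$ we have $\vartheta^2\ge M_2^2h$ if $h$ is small. For the remaining modes, $\xi+\delta^{-1}\le Ch^{-2}$. With $M_2$ large, \eqref{four} gives
\[
C_2h\|w\|_\delta^2\le\frac c4\|\vartheta w\|_\delta^2+Ch^{-1}\|w\|^2 .
\]
This case occurs only during a time interval of length $O(h)$. Thus we may take $\Gamma=C\tau^{-1/2}+Ch^{-1}\mathbf 1_{\{\Delta\le M_1h^2\}}$. The proposition is proved.
\end{proof}

\section{Proof of the Main Theorem and examples}

\begin{proof}[Proof of the Main Theorem]
For small $\ve$, the half-strip $\Sigma_{t_0}$ stays in a compact subset (modulo the period) of the strip of holomorphy of $V(\cdot,t_0)$. So at $t=t_0$ the function $w=U^\ve-\hU$ and its derivatives are $O(h^5)$. We shall show that, as long as the solution is holomorphic in $\Sigma_t$ and
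\begin{equation}\label{boot}
\|w\|_\infty\le\eta_1\sqrt\Delta
\end{equation}
with a small fixed $\eta_1$, we have
\begin{equation}\label{goal}
\|w\|^2\le Ch^7|\log h|,\qquad \|w_{xx}\|^2\le Ch^6\Delta^{-4}.
\end{equation}

\emph{The first estimate.} We write \eqref{weq} as $w_t=\p_x(\cB w+R)+J$, with $A=\int_0^1F'(\cT\hU+\sigma\cT w)\,\mathrm{d}\sigma$ in \eqref{Bop}. By \eqref{bds} and \eqref{boot}, Proposition \ref{energy} applies. Together with Lemma \ref{symm}(iv) it gives
\[
\dot E\le C\big(\Gamma E+F_1\sqrt E+F_2\big),\qquad F_1=\tau^{-1/2}\|R\|+\|J\|,\qquad F_2=|d^{-1/4}l_+R|_\delta^2+\|R\|_\delta^2 .
\]
By Proposition \ref{resid},
\[
F_1\le Ch^5\tau^{-1/2}\Delta^{-1},\qquad F_2\le Ch^{10}\big(\tau\Delta^{-5/2}+\tau^{-1}\Delta^{-3/2}+\Delta^{-2}\big).
\]
Since $\Delta\asymp(\tau+h)^2$ and $\tau\ge ch^2$, we get $\int F_1\,\mathrm{d}t\le Ch^{7/2}$ and $\int F_2\,\mathrm{d}t\le Ch^7|\log h|$. Gronwall's inequality proves the first estimate in \eqref{goal}.

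\emph{The second estimate.} The function $u=w_{xx}$ satisfies $u_t=\p_x(\cB u+N)+J_{xx}$. Now $A=F'(\cT\hU+\cT w)$ and $N=\cM N_1+R_{xx}$, where
\[
|N_1|\le C\big(\Delta^{-3/2}|\cT w|+\Delta^{-1/2}|\cT w_x|+|\cT w_x|^2\big).
\]
In case (S) the first component of $N_1$ vanishes. The inequality $\|g_x\|_{L^4}^2\le C\|g\|_{L^\infty}\|g_{xx}\|_{L^2}$ and \eqref{boot} give, on every line,
\[
\|N\|_y\le C\big(\Delta^{-3/2}\|w\|_y+\Delta^{-1/2}\|w_x\|_y+\eta_1\sqrt\Delta\,\|u\|_y\big)+\|R_{xx}\|_y .
\]
We insert this in \eqref{en}. We use $|\la SN,u\ra_\delta|\le C\|N\|_\delta\|u\|_\delta$, the bound $\Gamma+\tau^{-1/2}\le C\Delta^{-1/2}$, and Proposition \ref{resid}. For small $\eta_1$ the result is
\[
\frac{\mathrm{d}}{\mathrm{d}t}E(u)+c\sqrt\Delta\,\|u\|_\delta^2\le CI+Ch^{10}\Delta^{-13/2},
\]
where
\[
I=\Delta^{-7/2}\big(\|w\|_\delta^2+\|w\|^2\big)+\Delta^{-3/2}\big(\|w_x\|_\delta^2+\|w_x\|^2\big)+\Delta^{-1/2}\|u\|^2 .
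\]
By \eqref{four} and $\delta^{-1}\le C\Delta^{-1}$, we have
\[
I\le C\Delta^{-9/2}\sum_\xi(1+\Delta\xi)^4n_\xi,\qquad \sqrt\Delta\,\|u\|_\delta^2\ge c\Delta^{-9/2}\sum_\xi(\Delta\xi)^5n_\xi .
\]
The modes with large $\Delta\xi$ are thus absorbed by the left hand side, and
\[
\frac{\mathrm{d}}{\mathrm{d}t}E(u)\le C\Delta^{-9/2}\big(\|w\|^2+h^{10}\Delta^{-2}\big)\le Ch^6\Delta^{-9/2}.
\]
Integration in time gives the second estimate in \eqref{goal}.

\emph{Continuation.} Take $\xi_0=h^{-1/4}\Delta^{-1}$ in \eqref{agmon}. Then \eqref{goal} yields $\|w\|_\infty\le Ch^{1/4}|\log h|^{1/2}\sqrt\Delta$, which improves \eqref{boot} for small $\ve$. It remains to check that, for fixed $\ve$, the solution continues as long as \eqref{boot} holds.

In case (L), \eqref{sys} is an ordinary differential equation in the Banach algebra of bounded holomorphic functions on a fixed strip. In case (S) we solve \eqref{nls} by Duhamel's formula, with $|\psi|^2$ replaced by $\psi(x)\overline{\psi(\bar x)}$. We use the algebra of holomorphic functions with $H^1$ boundary values and a unimodular Floquet multiplier, on which the free Schr\"odinger group is unitary. The norm of $\psi$ is controlled by \eqref{boot}, since $\psi_x/\psi=\rho_x/2\rho+iv/\ve$. In both cases the local existence time is bounded below and higher regularity persists. As $\delta$ decreases, we can restart on the current strip. Hence the solution exists, and \eqref{goal} holds, up to $t=\ell h^2/\nu_c$.

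\emph{The asymptotics.} For real $x$, the mean value inequality gives
\[
|w|\le C\delta^{-1}\|w\|\le Ch^{3/2}|\log h|^{1/2}.
\]
By \eqref{bds} and Lemma \ref{struct}(a), $\hU(x,t)=V(x,t)+O(h)$ for $t\le0$. This proves $U^\ve=V+O(\ve^{2/5})$.

Now let $x$ be real with $|\zeta|\le Mh^2$, and put $X=\zeta/h^2-k$. Then $\tau\asymp d\asymp h^2$, and $h^2X$ is the value of $\zeta$ at the retarded time. Lemma \ref{struct}(d) gives $\tV=V_c+2h\re(e\,p(X))+O(h^2)$. Since $\omega/h^2=X+O(h)$ and $e_*=e+O(h)$, we also have $W_+=he\,\varphi(X)+O(h^2)$. Thus
\[
\hU=V_c+2h\re\big(e\,Y(\zeta/h^2)\big)+O(h^2),
\]
and \eqref{mainf} follows. The theorem is proved.
\end{proof}

We now examine the hypotheses for \eqref{lat} and \eqref{nls}. The eigenvalues of $B$ are, respectively,
\[
\frac{\sin(\theta/2)}{\theta/2}\Big(-m\sin v\cos\frac\theta2\pm i\sqrt{\nu^2-m^2\cos^2v\,\sin^2\frac\theta2}\,\Big)
\qquad\text{and}\qquad -v\pm i\sqrt{\nu^2-\frac{\theta^2}4}\,,
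\]
where $\nu^2=m\rho\cos v\,(f'+\mu\cos v)$ for \eqref{lat} and $\nu^2=\rho f'$ for \eqref{nls}. So $\re\gamma>0$ holds automatically, and (A2) just says that $\nu^2$, at time $t=0$, attains its maximum only at the catastrophe. For \eqref{nls}, and for \eqref{lat} at $v=0$, the $\rho$- and $v$-components of $e$ satisfy $m e_v=-i\nu e_\rho/\rho$, with $m=1$ for \eqref{nls}. Hence
\begin{equation}\label{ab}
\al=-(\nu_\rho+\nu/\rho)\,e_\rho,\qquad \beta=-(\nu_\rho-\nu/\rho)\,\bar e_\rho .
\end{equation}
We shall also use that, for $y>0$ and $s\ge0$, the number $g=\sqrt{s+iy}-\sqrt s$ satisfies
\begin{equation}\label{gg}
0\le\re g\le\im g\le\sqrt{y/2}.
\end{equation}

\begin{cor}\label{power}
For \eqref{nls} with $f(\rho)=\rho^\sigma$, $0<\sigma\le2$, the Main Theorem applies to every $V$ that satisfies (A1) and $\rho(x,0)\le\rho(0,0)-c|x|^{1/2}$ for $|x|\le\pi$.
\end{cor}

\begin{proof}
Hypothesis (A2) holds because $\nu$ increases with $\rho$. By \eqref{sqrt} and \eqref{ab}, the cusp condition gives $|\arg\al|<\pi/4$. Moreover $\beta=-a\bar\al$, with $a=(2-\sigma)/(2+\sigma)\in[0,1)$. For $y>0$ the left hand side of (A3) is $\re[\al(\sqrt{iy}-ag)]$. By \eqref{gg}, the number $\sqrt{iy}-ag$ has argument in $[0,\pi/4]$ and modulus at least $(1-a)\sqrt{y/2}$. The case $y<0$ is symmetric. The corollary is proved.
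\end{proof}

\begin{pro}
Consider \eqref{lat} or \eqref{nls}, and a state $(\rho_0,0)$ at which $\nu>0$ and $\nu_\rho>0$. Then (A1)--(A3) hold for a family of solutions $V$ near this state which depends on an arbitrary holomorphic function. This applies to every $\rho_0>0$ for the focusing AL equation, and for \eqref{lat} and \eqref{nls} with $f=\rho^\sigma$, $\sigma>0$.
\end{pro}

\begin{proof}
Let $\lambda_0$ and $\nu_0$ be the values of $\lambda_+$ and $\nu$ at $(\rho_0,0)$. Choose a Riemann invariant $r_+$ that vanishes there, with $\p\rho/\p r_+>0$. Put $r_+=a\varsigma$, with $a>0$ small and $\varsigma$ in the annulus $1/5\le|\varsigma|\le2$. For $Z=i(x+\lambda_0t)$, the equations \eqref{hod} read
\[
\p_{\bar\varsigma}Z=i(\lambda_0-\lambda_+)\,\p_{\bar\varsigma}t,\qquad t=-\re Z/\nu_0 .
\]
Let $Z_0=\varsigma-1-\log\varsigma$, and let $\phi$ be any small function holomorphic near the annulus. Since $\lambda_0-\lambda_+=O(a)$, the Cauchy-Green operator and a Neumann series in $C^{3,1/2}$ give a solution $Z=Z_0+\phi+O(a)$ with $Z-Z_0$ single-valued. It is real analytic by ellipticity.

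The function $\re Z_0$ has a single critical point $\varsigma=1$, a nondegenerate saddle. Its level set through this point contains a loop in $|\varsigma|\le1$ around the origin, with a right-angled corner at $\varsigma=1$, and $\re Z_0>0$ inside the loop. This picture persists for $t$. By \eqref{hod}, $\mathrm{d}x$ vanishes at the saddle, and $\mathrm{d}x\wedge\mathrm{d}t\ne0$ elsewhere. Along the loop $x$ changes by $2\pi$. After a translation of $x$ and $t$, the inverse map on the inner side of the loop is thus a periodic solution satisfying (A1).

We have $\nu=\nu_0+ca\re\varsigma+O(a^2)$ in $C^1$, with $c>0$. On the unperturbed loop, $\re\varsigma$ is maximal only at the corner, where its one-sided derivatives do not vanish. Hence (A2) holds.

For $Z_0$ we have $\varsigma=1-\sqrt{2Z_0}+\dots$. So $e_\rho/a$ tends to a negative number as $a,\phi\to0$. By \eqref{ab}, $(\al,\beta)/a$ tends to a real pair $(\al_0,\beta_0)$ with $\al_0>0$ and $\al_0+\beta_0>0$. By \eqref{gg}, this pair satisfies (A3) with $c=\min(\al_0,\al_0+\beta_0)/\sqrt2$, and (A3) is an open condition on $(\al,\beta)$. The proposition is proved.
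\end{proof}

\section{Conclusion}

We have shown that, under (A1)--(A3), the focusing AL lattice follows its dispersionless limit up to the gradient catastrophe, and is then described by the tritronqu\'ee solution. The same holds for all systems of types (L) and (S). Neither a Lax pair nor a Hamiltonian structure is needed. The equation enters \eqref{mainf} only through its dispersionless limit and the constant $\gamma$.

Hypotheses (A2) and (A3) and the restriction on $t_0$ come from our use of horizontal strips. Curved domains may allow one to weaken them. We do not know whether they can be removed, since unstable waves generated elsewhere might reach a finite amplitude before the catastrophe. Our method also stops before the first pole of $Y$. For the cubic equation \eqref{nls} the poles correspond to Peregrine breathers \cite{BT}, and it would be interesting to find what replaces them in the non-integrable case.

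\end{document}
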